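# Convergence and exact Gevrey order of the Kato–Deprit series

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nikolaev proved that the Kato series $-S_H\,\partial_\alpha H$ formally normalizes a perturbed Hamiltonian. We study its growth for perturbed harmonic oscillators. For every vector of nonzero frequencies, resonant or not, we find its exact Gevrey order for almost every polynomial perturbation of sufficiently high degree, and show that no other normalization does better. For almost every cubic perturbation all normal forms diverge. At a nonresonant, nondegenerate elliptic equilibrium with two degrees of freedom, the Kato series converges if and only if the Birkhoff normal form does.

## 1. Setting and results

### 1.1 Setting

Let $d\ge2$ and $\omega\in(\mathbb R\setminus\{0\})^d$. Put
$$x_j=\frac{q_j-ip_j}{\sqrt2},\qquad y_j=\frac{q_j+ip_j}{\sqrt2},\qquad I_j=x_jy_j,\qquad H_0=\omega\cdot I,$$
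$$L_GF=\{F,G\}=i\sum_j(F_{x_j}G_{y_j}-F_{y_j}G_{x_j}).$$
The monomial $x^ay^b$ has *harmonic* $k=a-b$. Write $F_{[k]}$ for the part of $F$ of harmonic $k$, and $\overline F=F_{[0]}$. If $h=h(I)$, then $L_hF_{[k]}=i(k\cdot\nabla h)F_{[k]}$. Let $PF=\sum_{k\cdot\omega=0}F_{[k]}$, and call $F$ *resonant* if $PF=F$. For integer vectors, $|k|=\sum|k_j|$.

A *family* is a series $H=H_0+\sum_{n\ge1}\alpha^nV_n\in\mathbb C[[x,y]][[\alpha]]$. A generator $G$ defines a Lie transform $U$ by $\partial_\alpha U=L_GU$, $U|_{\alpha=0}=1$. The generator is *normalizing* if $N=U^{-1}H$ is resonant, and $N$ is then a *normal form*. Normalizing generators exist by the usual order-by-order construction. For resonant $\omega$ the normal form is generally not unique.

A Hamiltonian $K=H_0+{}$(terms of degree $\ge3$) has the *scaled family* $\alpha^{-2}K(\alpha x,\alpha y)$. Each Birkhoff–Gustavson normal form of $K$ scales to a normal form of this family.

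With $\mathsf R_0=(L_{H_0}-z)^{-1}$, define
$$\mathsf R_H(z)=\sum_{r\ge0}(-1)^r\mathsf R_0(L_{H-H_0}\mathsf R_0)^r,\qquad P_H=-\operatorname*{Res}_{z=0}\mathsf R_H,\qquad S_H=\operatorname*{Res}_{z=0}z^{-1}\mathsf R_H. \tag{1}$$
The residues are taken coefficientwise. The *Kato generator* is $G^\star=-S_H\,\partial_\alpha H$. Its transform and normal form are denoted $U^\star$ and $N^\star$.

Let $\|F\|_\rho=\sum|F_{ab}|\rho^{|a|+|b|}$. A series $\sum\alpha^nF_n$ belongs to $\mathcal G^s$, $s\ge0$, if $\|F_n\|_\rho\le C^{n+1}n!^s$ for some $\rho,C>0$. Thus $\mathcal G^0$ consists of the convergent series. The *Gevrey order* is the infimum of the admissible $s$.

Let $\tau(\omega)\in[0,\infty]$ be the infimum of the $\tau\ge0$ such that, for some $\gamma>0$,
$$|k\cdot\omega|\ge\gamma|k|^{-\tau}\quad\text{whenever }k\cdot\omega\ne0. \tag{2}$$

### 1.2 Previous results

**Formal theory.** The main theorem of Nikolaev [N1], extended in [N2] to families nonlinear in $\alpha$, says that the normalizing generators are $G^\star+P_HF$. Both papers leave convergence aside, as does Treschev's recent explicit formula for the normal form [T].

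**Upper bounds.** Gevrey-type bounds for the classical algorithms are well known; see [GDFGS, MP].

**Divergence.** For nonresonant $\omega$, Siegel [S] proved generic divergence of the transformation. Pérez-Marco [PM] showed that the normal form either always converges or generically diverges. Gong [G] found divergent normal forms for some Liouville frequencies. Krikorian [Kr] and Fayad [F] proved generic divergence for all nonresonant frequencies. These theorems concern spaces of analytic functions, and Fayad's examples are non-polynomial entire functions. They do not treat resonant normal forms or give the Gevrey order.

**Convergent normal forms.** Convergence of the normal form is known to imply convergence of a normalization when the normal form is a function of $H_0$ and $\omega$ satisfies an arithmetic condition [R2, B]; see [LS] for invariant tori. Krikorian [Kr, §1.1] asks whether a convergent *nondegenerate* Birkhoff normal form at a Diophantine elliptic equilibrium forces integrability. For twist maps he proves that it improves the measure estimate for invariant curves.

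### 1.3 New results

**Theorem 1 (the Kato normalization is optimal).** Let $H$ be a convergent family.

(a) If a normalizing generator belongs to $\mathcal G^s$, then so do its normal form, $G^\star$ and $N^\star$. In particular, $G^\star$ converges if any normalizing generator does.

(b) Under (2), $G^\star\in\mathcal G^{1+\tau}$. If also $PV_1=0$, then $G^\star\in\mathcal G^{(1+\tau)/2}$.

Part (b) carries bounds of the classical type over to the Kato series. The main results are the next two theorems.

**Theorem 2 (matching lower bounds).** Let $\mathcal V$ be a finite-dimensional vector space of real polynomials, and let $H$ be any family, for example $H=H_0$. The following hold for all $V\in\mathcal V$ outside a meagre set of measure zero.

(a) If $\mathcal V$ contains $q_1^3,q_2^3,q_1^2q_2$, then every normal form of $H+\alpha V$ diverges.

(b) If $\mathcal V$ contains $q_1^4,\dots,q_d^4$ and $q_1^2\cdots q_d^2$, then every normal form of $H+\alpha V$ has Gevrey order at least $1+\tau(\omega)$.

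(c) If $\mathcal V$ is as in (b) and its elements have no terms of degree below 3, then every normal form of the scaled family of $H_0+V$ has Gevrey order at least $(1+\tau(\omega))/2$.

Moreover, for every nonresonant $\omega\in\mathbb R^3$, the quartic polynomial
$$\omega_1(I_1+q_1^3)+\omega_2(I_2+q_2^3)+I_3(\omega_3+q_1q_2) \tag{3}$$
has a divergent Birkhoff normal form.

Theorems 1 and 2 together give the exact order.

**Corollary.** Let $m\ge2d$. For almost every polynomial $V$ of degree at most $m$, the Kato generator and Kato normal form of $H_0+\alpha V$ have Gevrey order exactly $1+\tau(\omega)$. No other normalizing generator or normal form has smaller order.

If $\omega$ is nonresonant, then for almost every $V$ with terms of degrees $3,\dots,m$, the Birkhoff normal form of $H_0+V$, as a series in $I$, has Gevrey order exactly $1+\tau(\omega)$.

**Theorem 3 (convergence criterion).** Let $d=2$ and $\omega_1/\omega_2\notin\mathbb Q$. Let $K=H_0+{}$(terms of degree $\ge3$) be real analytic, with Birkhoff normal form $N(I)$. Assume that the part of $N$ quadratic in $I$ is not a multiple of $(\omega\cdot I)^2$. Then the following are equivalent:

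1. $N$ converges.
2. The Kato generator of the scaled family of $K$ converges.
3. Near $0$, $K$ has an analytic first integral functionally independent of $K$.

The hypothesis follows from either Kolmogorov or isoenergetic nondegeneracy. So Theorem 3 answers Krikorian's question for such equilibria in two degrees of freedom, with no Diophantine condition.

To my knowledge, Theorem 2 and the implication $1\Rightarrow3$ are new. We do not settle Krikorian's question for maps or for $d\ge3$. Nor does Theorem 2 decide the individual case of the classical Hénon–Heiles system.

## 2. Proof of Theorem 1

If $U_1,U_2$ have generators $G_1,G_2$, then $U_1U_2$ has generator $G_1+U_1G_2$. We first recover Nikolaev's theorem in the form we need. The proof works over any commutative $\mathbb C$-algebra of coefficients.

**Lemma 1.** If $G$ is normalizing, with transform $U$ and normal form $N$, then
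$$G^\star=(1-UPU^{-1})G.$$
Moreover $N^\star=W^{-1}N$, where $W$ is a Lie transform with a resonant generator.

*Proof.* The operator $L_N$ commutes with $P$ and is invertible on $\ker P$. On the range of $P$ it is $O(\alpha)$, so there $\mathsf R_N=-\sum_{j\ge0}L_N^jz^{-j-1}$. Hence $S_NP=0$ and $S_NL_N=1-P$.

Since $L_H=UL_NU^{-1}$, we have $S_H=US_NU^{-1}$. Applying $S_H$ to $U\partial_\alpha N=\partial_\alpha H+L_HG$ gives the formula for $G^\star$. By the composition rule, $U^\star=UW$, where $W$ has generator $-PU^{-1}G$. ∎

For homogeneous $F,G$ of degrees $m,m'$,
$$\|\{F,G\}\|_\rho\le mm'\rho^{-2}\|F\|_\rho\|G\|_\rho .$$
Let $F_0,\dots,F_r$ be homogeneous, with degrees summing to $M$, and put $\rho'=e^{-2}\rho$. All intermediate degrees are at most $M$, and $\prod_{i\ge1}\deg F_i\le e^M$. Therefore
$$\|L_{F_r}\cdots L_{F_1}F_0\|_{\rho'}\le\rho'^{-2r}M^re^{-M}\prod_i\|F_i\|_\rho\le\rho'^{-2r}\,r!\prod_i\|F_i\|_\rho. \tag{4}$$
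By multilinearity, the final bound holds for arbitrary series.

**Part (a).** The coefficient of $\alpha^n$ in $U^{\pm1}$ is a sum over compositions $n=n_1+\dots+n_r$. Each term is a product of the operators $L_{G_{n_i-1}}$, with a scalar factor of modulus at most $1/r!$. There are at most $2^n$ compositions, and $\prod n_i!\le n!$. So (4) gives
$$G,F\in\mathcal G^s\ \Longrightarrow\ U^{\pm1}F\in\mathcal G^s. \tag{5}$$
Since $P$ does not increase norms, (a) follows from Lemma 1.

**Part (b).** Expand (1) into homogeneous components as above, and compute the residue on the circle $|z|=\varepsilon=\gamma M^{-\tau}/2$. (Terms with $M=0$ vanish.) On this circle $\mathsf R_0$ has norm at most $1/\varepsilon$ on polynomials of degree at most $M$. Hence
$$\Big\|\operatorname*{Res}_{z=0}z^{-1}\mathsf R_0L_{F_r}\mathsf R_0\cdots L_{F_1}\mathsf R_0F_0\Big\|_{\rho'}\le C^{r+1}M^{r+\tau(r+1)}e^{-M}\prod_i\|F_i\|_\rho.$$
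The factor before the product is at most $C'^{\,r+1}r!^{1+\tau}$. In the coefficient of $\alpha^n$ we have $r\le n$, so $G^\star\in\mathcal G^{1+\tau}$.

If $PV_1=0$, put $\chi=S_{H_0}V_1$, which converges. Then $\tilde H=e^{\alpha L_\chi}H=H_0+O(\alpha^2)$ is convergent. In its Kato series $r\le n/2$, so its Kato generator $\tilde G$ lies in $\mathcal G^{(1+\tau)/2}$. The generator $-\chi+e^{-\alpha L_\chi}\tilde G$ normalizes $H$ and lies in the same class by (5). Now apply (a). ∎

## 3. Proof of Theorem 2

We construct invariants shared by all normal forms and compute their second variation at a system of uncoupled oscillators. Quadratic dependence on a parameter is also used in [G, F]. The polynomial inequality in §3.4 is used as in [PM], and the use of an extra action as a parameter in (3) comes from [F].

### 3.1 Invariants

For $F=\sum F_{ab}x^ay^b$, set
$$\langle F\rangle_j=\sum_{|\ell|=j}\ell!\,\omega^{-\ell}F_{\ell\ell}.$$
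If $F$ has harmonic $-k$ and $G$ has harmonic $k$, then
$$\{F,G\}=-i\,k\cdot\partial_I(FG),\qquad \langle\{F,G\}\rangle_j=-i(k\cdot\omega)\langle FG\rangle_{j+1}. \tag{6}$$
The first identity is checked on monomials. The second follows because $I_l$ divides $FG$ whenever $k_l\ne0$.

Thus $\langle\{F,G\}\rangle_j=0$ for every $F$ and every resonant $G$. By Lemma 1, the numbers
$$T_{n,j}=\langle N_n\rangle_j/j!$$
are the same for all normal forms $N=\sum\alpha^nN_n$ of a family. Since $\ell!\le j!$, if some normal form lies in $\mathcal G^s$ then
$$|T_{n,j}|\le C^{n+j+1}n!^s\quad\text{for all }n,j. \tag{7}$$

**Lemma 2.** Let $h=H_0+O(\alpha)$ depend only on $\alpha$ and $I$, and let $g=O(\alpha)$. Modulo $t^3$, the family $h+tg$ has a normal form with
$$[t^2]\,\overline N=-\frac12\sum_{k\cdot\omega\ne0}k\cdot\partial_I\frac{g_{[k]}g_{[-k]}}{k\cdot\nabla h}. \tag{8}$$
Consequently every normal form satisfies
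$$[t^2]\langle N\rangle_j=-\frac12\Big\langle\sum_{k\cdot\omega\ne0}\frac{k\cdot\omega}{k\cdot\nabla h}\,g_{[k]}g_{[-k]}\Big\rangle_{j+1}. \tag{9}$$

*Proof.* Work over $\mathbb C[t]/(t^3)$ and put $\chi=\sum_{k\cdot\omega\ne0}g_{[k]}/(ik\cdot\nabla h)$. Then
$$e^{tL_\chi}(h+tg)=h+tPg+\tfrac12t^2\{g+Pg,\chi\}.$$
A second step of the same kind applies $P$ to the last term. Since $\{Pg,\chi\}$ has no harmonic zero, both formulas follow from (6). ∎

### 3.2 Two anharmonic oscillators

Let $\mu\in\{1,2\}$. The oscillator $I+q^{\mu+2}$ has one degree of freedom, so it has a real convergent normalization. Its normal form is
$$\eta(I)=I-\tfrac{15}4I^2+\cdots\quad(\mu=1),\qquad \eta(I)=I+\tfrac32I^2+\cdots\quad(\mu=2).$$
Express $q^\mu$ in normalizing coordinates, and write the product of its harmonics $\mu l$ and $-\mu l$ as $I^\mu a_l(I)$. For $\mu=2$ there are no odd harmonics. We have $a_{-l}=a_l$, $a_1(0)\ne0$ and $a_2(0)=0$.

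**Lemma 3.** There is a holomorphic germ $\xi\not\equiv0$, with $\xi(0)=0$, such that
$$a_l=a_1\,\frac{l^2\xi^{l-1}(1-\xi)^2}{(1-\xi^l)^2}\qquad(l\ge1).$$

*Proof.* On a small real orbit, $q^\mu$ is an affine function of the square of a Jacobi function $\operatorname{sn}$, whose argument is affine in time. The $l$-th Fourier coefficient of $\operatorname{sn}^2$ is proportional to $lQ^l/(1-Q^{2l})$, where $Q\in(0,1)$ is the nome [DLMF, §22.11]. This proves the formula for small $I>0$, with $\xi=Q^2$.

The case $l=2$ reads $a_2/a_1=4\xi/(1+\xi)^2$. The right side is injective on $(0,1)$ and locally invertible at $0$. So $\xi$ extends holomorphically to $I=0$ and vanishes there. The identity theorem finishes the proof. ∎

On a fixed small disc we therefore have
$$|w|^{C|l|}\le|a_l(w)|\le Cl^22^{-|l|}\qquad(l\ne0), \tag{10}$$
and the order of vanishing of $a_l$ at $0$ is strictly increasing in $l\ge1$. We need three further facts.

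* For $\mu=2$, $a_0(0)=1$ and $a_l(w)\ge0$ for all small real $w$, of either sign. Indeed, by reality the product of the harmonics $\pm2l$ has the form $I^{2|l|}|c(I)|^2$ for real $I$.
* For $\mu=1$, write the product of the harmonics $\pm l$ of $q^2$ as $I^2\tilde a_l(I)$. The equation $\ddot q+q+3q^2=0$ gives $9w\,\tilde a_l=(l^2\eta'^2-1)^2a_l$. So $\tilde a_l$ decays geometrically in $l$, and for $|l|\ge2$ it has no zero on a fixed punctured disc.
* For $I+\beta q^{\mu+2}$, scaling replaces the argument of $\eta'$, $a_l$ and $\tilde a_l$ by $\beta^{2/\mu}I$. These functions do not depend on the normalization. By Lemma 1, two normalizations differ by the flow of a function of $I$, which preserves products of opposite harmonics.

### 3.3 Three divergent series

Put $\Delta_k(w)=\sum_jk_j\omega_j\eta'(w_j)$. With $\mu=1$ and $k\in\mathbb Z^2$, define
$$\Psi_3=\sum_{k\cdot\omega\ne0}\frac{(k\cdot\omega)\,\tilde a_{k_1}(w_1)a_{k_2}(w_2)}{\Delta_k(w)},\qquad 
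\Xi=\sum_{k\cdot\omega\ne0}k\cdot\partial_w\frac{w_1w_2\,a_{k_1}(w_1)a_{k_2}(w_2)}{\Delta_k(w)}.$$
With $\mu=2$ and $k\in\mathbb Z^d$, define
$$\Psi_4=\sum_{k\cdot\omega\ne0}\frac{k\cdot\omega}{\Delta_k(w)}\prod_{j=1}^da_{k_j}(w_j).$$
These are well-defined formal power series, because the order of the $k$-th term tends to infinity with $|k|$.

**Lemma 4.** The series $\Psi_3$ and $\Xi$ diverge.

*Proof.* Choose coprime $k_1,k_2$, of modulus at least 2, with $-k_2\omega_2/(k_1\omega_1)$ close to 1 but different from 1. Since $\eta''(0)\ne0$, the function $\Delta_k(\cdot,0)$ has a simple zero $w_*\ne0$. We can make $w_*$ arbitrarily small.

Let $m$ be the order of $a_{k_2}$ at $0$, and take the coefficient of $w_2^m$ in either series. Only indices $k'$ with $|k_2'|\le|k_2|$ contribute. For large $|k_1'|$ their denominators are bounded below and their numerators decay geometrically. So this coefficient is meromorphic in $w_1$ on a disc independent of $k$.

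A term can be singular at $w_*$ only if $k'$ is parallel to $k$, which forces $k'=\pm k$. These two terms are equal. Each has a pole at $w_*$, because $a_{k_1}(w_*)$ and $\tilde a_{k_1}(w_*)$ are nonzero. Thus the coefficients of the powers of $w_2$ have no common disc of convergence. ∎

**Lemma 5.** If $\Psi_4=\sum c_\ell w^\ell$ satisfies $|c_\ell|\le C^{|\ell|+1}|\ell|!^\sigma$, then $\sigma\ge1+\tau(\omega)$.

*Proof.* Take $0<\tau'<\tau(\omega)$, or $\tau'=0$ if $\tau(\omega)=0$. There are infinitely many $k$ with
$$0<|k\cdot\omega|\le C|k|^{-\tau'}. \tag{11}$$
For $\tau'=0$ this holds because $d\ge2$: given $k_2$, choose $k_1$ with $0<|k_1\omega_1+k_2\omega_2|\le|\omega_1|$. Fix $\nu\in\{\pm1\}^d$ such that $k\cdot\nu=|k|$ for infinitely many of these $k$.

Define real analytic germs $w_j(z)$ by $\omega_j\eta'(w_j(z))=\omega_j+\nu_jz$. Each has a simple zero at $0$. Then
$$f(z):=\Psi_4(w(z))=\sum_{k\cdot\omega\ne0}\frac{A_k(z)}{1-\lambda_kz},\qquad \lambda_k=-\frac{k\cdot\nu}{k\cdot\omega},\qquad A_k=\prod_ja_{k_j}(w_j(z)).$$
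The hypothesis gives $|[z^n]f|\le C^{n+1}n!^\sigma$.

Write $A_k=\sum_iA_{k,i}z^i$ and $\|A_k\|=\sum_i|A_{k,i}|r^i$. By §3.2, for small $r$,
$$\sum_k\|A_k\|<\infty,\qquad A_k(z)\ge|z|^{C_0|k|}\quad(-r\le z\le r).$$
The $k$-th term contributes $\sum_{i\le n}A_{k,i}\lambda_k^{n-i}$ to $[z^n]f$. If $|\lambda_k|\le1/r$, this has modulus at most $r^{-n}\|A_k\|$. If $|\lambda_k|>1/r$, it differs from $\lambda_k^nA_k(1/\lambda_k)$ by at most $r^{-n}\|A_k\|$.

For even $n$, all the numbers $\lambda_k^nA_k(1/\lambda_k)$ are nonnegative. Keeping just one of them gives
$$[z^n]f\ge|\lambda_k|^{\,n-C_0|k|}-Cr^{-n}.$$
Along our sequence of $k$, (11) gives $|\lambda_k|\ge c|k|^{1+\tau'}$. Take $n=2M|k|$, with $M$ a large fixed integer, and let $|k|\to\infty$. This yields $\sigma\ge(1+\tau')(1-C_0/2M)$. Now let $M\to\infty$ and $\tau'\to\tau(\omega)$. ∎

### 3.4 End of the proof

By (1), each coefficient of $N_n^\star$ is a polynomial in the coefficients of $V_1,V_2,\dots$. It is homogeneous of weight $n$ when $V_l$ has weight $l$. So in each of (a)–(c), $T_{n,j}$ is a polynomial of degree at most $n$ on $\mathcal V$. In (a) and (b), its part of degree $n$ is the same as for $H=H_0$.

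Fix $s$ and $C$. The set $E_{s,C}$ of $V$ satisfying $|V|\le C$ and (7) is compact. Suppose it has positive measure. The Remez inequality of [BG] says that, for a measurable subset $E$ of a cube $Q\subset\mathbb R^M$ and a real polynomial $T$ of degree at most $n$,
$$\sup_Q|T|\le\big(4M|Q|/|E|\big)^n\sup_E|T|.$$
Apply it to real and imaginary parts. It follows that **every coefficient** of the polynomial $T_{n,j}$ satisfies (7), with a larger constant.

**Part (a).** Take $s=0$ and restrict to
$$V=\omega_1b_1q_1^3+\omega_2b_2q_2^3+tq_1^2q_2.$$
For $H=H_0$, normalize the two oscillators and apply (9):
$$[t^2]\langle N\rangle_j=-\tfrac12\alpha^2\big\langle I_1^2I_2\,\Psi_3(\alpha^2b_1^2I_1,\alpha^2b_2^2I_2)\big\rangle_{j+1}.$$
Take $n=2|\ell|+2$ and $j=|\ell|+2$. The monomial $t^2b^{2\ell}$ has degree $n$, so its coefficient in $T_{n,j}$ does not depend on $H$. That coefficient has modulus at least $c^{|\ell|+1}|[w^\ell]\Psi_3|$, since $a!\ge d^{-|a|}|a|!$ for multi-indices $a$. Hence $\Psi_3$ converges, contradicting Lemma 4.

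**Parts (b) and (c).** Restrict to $V=\sum_j\omega_jb_jq_j^4+t\,q_1^2\cdots q_d^2$, and in (b) first take $H=H_0$. The family is
$$\sum_j\omega_j(I_j+\alpha^\kappa b_jq_j^4)+t\alpha^{\kappa'}q_1^2\cdots q_d^2,$$
where $(\kappa,\kappa')=(1,1)$ in (b) and $(2,2d-2)$ in (c). By (9),
$$[t^2]\langle N\rangle_j=-\tfrac12\alpha^{2\kappa'}\big\langle I_1^2\cdots I_d^2\,\Psi_4(\alpha^\kappa b_1I_1,\dots,\alpha^\kappa b_dI_d)\big\rangle_{j+1}.$$
Take the coefficient of $t^2b^\ell$ with $n=\kappa|\ell|+2\kappa'$ and $j=|\ell|+2d-1$. In (b) this monomial has degree $n$, so the coefficient again does not depend on $H$. We obtain $|c_\ell|\le C^{|\ell|+1}|\ell|!^{\kappa s}$. By Lemma 5, $\kappa s\ge1+\tau(\omega)$.

Taking rational $s$ and integer $C$, we see that in each case the exceptional $V$ lie in a countable union of compact null sets. Such a union is null and meagre.

**The example.** The action $I_3$ commutes with all functions of $I_3,x_1,y_1,x_2,y_2$. So (3) can be normalized with $t=I_3$ treated as a parameter. By (8), the coefficient of $I_3^2$ in its unique Birkhoff normal form is $-\frac12\Xi(I_1,I_2)$. This diverges by Lemma 4. ∎

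## 4. Proof of Theorem 3

We use Ito's theorem [I]: a holomorphic Hamiltonian with two degrees of freedom, a nonresonant equilibrium and a second, functionally independent holomorphic integral has a convergent Birkhoff normalization.

Scaling such a normalization gives a convergent generator, so $3\Rightarrow2$ by Theorem 1(a). The same theorem gives $2\Rightarrow1$. It remains to prove $1\Rightarrow3$.

Assume that $N$ converges, and put $\theta=\partial_2N/\partial_1N$. The vector $\nabla\theta(0)$ is a nonzero multiple of the Hessian $N''(0)$ applied to $(-\omega_2,\omega_1)$. By hypothesis it is nonzero. Exchanging the indices if necessary, assume $\partial_1\theta(0)\ne0$.

In §§4.1, 4.3 and 4.4, *degree* means degree in $(x_2,y_2)$ only, and $O_m$ denotes terms of degree at least $m$. We normalize along the periodic orbits in $\{x_2=y_2=0\}$. This could create poles at resonant orbits. We show that convergence of $N$ excludes them, and that a normalization without poles yields convergent integrals.

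### 4.1 Preparation

We first arrange that $K=N+O_3$, by a real analytic symplectic change of variables.

Lyapunov's centre theorem [SM, §§16–17] gives an analytic invariant surface tangent to the $(q_1,p_1)$-plane. Straighten it by the relative Darboux theorem, and normalize the one-degree-of-freedom system on it. Then $K=h(I_1)+O_2$.

The monodromy of the normal variational equation over the period $2\pi/h'(I_1)$ depends analytically on the initial point $(q_1,p_1)$. At the origin it is an irrational rotation. So it preserves a unique positive quadratic form in $(q_2,p_2)$ with the same determinant as $I_2$. This form depends analytically on $(q_1,p_1)$, and by uniqueness it is invariant under the variational flow.

The time-one map of a Hamiltonian of degree 2 carries this form to $I_2$, modulo $O_3$. Then $\{I_2,K\}=O_3$, so
$$K=h(I_1)+c(x_1,y_1)I_2+O_3.$$
The time-one map of $I_2\sum_{k\ne0}c_{[k]}/(ikh')$ replaces $c$ by $\overline c$. The remaining formal normalization changes only terms $O_3$. By uniqueness of the Birkhoff normal form, $K=N+O_3$.

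### 4.2 A lemma in one degree of freedom

Here degrees and harmonics refer to variables $X,Y$, and $I=XY$.

**Lemma 6.** Let $B=\delta I+O(I^2)\in\mathbb C[[\delta,I]]$. Let $F=B+g+O_{D+1}\in\mathbb C[[\delta,X,Y]]$, where $g$ is homogeneous of degree $D\ge3$. Suppose that $F=B\circ\Phi$ for a formal area-preserving map $\Phi$, tangent to the identity, with coefficients in $\mathbb C((\delta))$. Then $g_0=g|_{\delta=0}$ satisfies $\overline{g_0^{\,n}}=0$ for all $n\ge1$.

*Proof.* Define a linear functional $\mathsf E$ by $\mathsf E(I^n)=n!(\beta\delta)^{-n}$ and $\mathsf E(X^aY^b)=0$ for $a\ne b$. For $f=O_3$, define the formal integral of the 2-form $A\,e^{-\beta(\delta I+f)}dX\wedge dY$ to be
$$\mathsf E(Ae^{-\beta f})\in\mathbb C((\delta))[[\beta^{-1}]].$$
We have $\mathsf E(\partial_Xu)=\beta\delta\,\mathsf E(Yu)$, and likewise with $X$ and $Y$ exchanged. So the integral vanishes on exact forms. It is therefore invariant under formal maps tangent to the identity: join the map to the identity by a segment and differentiate. In particular, $e^{-\beta F}dX\wedge dY$ and $e^{-\beta B}dX\wedge dY$ have the same integral.

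A term $\delta(Yu+Xv)$ of degree $j\ge3$ is removed by $(X,Y)\mapsto(X-u,Y-v)$, which otherwise changes only higher degrees. These maps have coefficients in $\mathbb C[[\delta]]$ and need not preserve area. Using maps with $v=0$ and $u=X\cdot(\text{function of }\delta,I)$, bring $B$ to the form $\delta I+b(I)$, where $b=O(I^2)$ is independent of $\delta$. Apply the same maps to $F$, and then continue from degree $D$. This brings $F$ to
$$\delta I+b(I)+f(X,Y),\qquad f=g_0+O_{D+1}\ \text{ independent of }\delta.$$

Let $A=\sum_j\delta^jA_j$ and $\tilde A=\sum_j\delta^j\tilde A_j$ be the Jacobians of the changes applied to $F$ and $B$. Both are $1+O_1$, and
$$\mathsf E\big(e^{-\beta b}(Ae^{-\beta f}-\tilde A)\big)=0.$$
In this identity discard the positive powers of $\delta$, and replace $\delta^{-n}$ by $(\beta I)^n/n!$ for $n\ge0$. This operation sends $\mathsf E(\delta^jI^n)$ to $(\beta^{-1}\partial_I)^jI^n$. Multiplying the result by $e^{\beta b}$ gives
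$$\sum_{j\ge0}\big(\beta^{-1}\partial_I-b'(I)\big)^ju_j=0,\qquad u_j=\overline{A_je^{-\beta f}-\tilde A_j}. \tag{12}$$
All these sums converge in the filtration in which $X,Y$ have weight 1 and $\beta$ has weight $-5/2$.

Now give $\beta$ weight $-D$ instead. Every monomial of every $u_j$ has nonnegative weight, and $\beta^{-1}\partial_I-b'$ strictly raises weight. So the part of (12) of weight zero comes from $u_0$ alone. It reads $\overline{e^{-\beta g_0}}=1$. ∎

We will combine this with a theorem of Duistermaat and van der Kallen [DK]: *if a Laurent polynomial in one variable contains both a positive and a negative power, then one of its positive powers has a nonzero constant term.*

### 4.3 There are no poles

Let $\mathbb D=\{|x_1|,|y_1|<r\}$. Choose $r$ so small that $K$ and $N$ are holomorphic near the closure of $\mathbb D\times\{0\}$. We also require that, near the closed disc $|z|\le r^2$, $\partial_1N(z,0)\ne0$ and $\theta(z,0)$ is injective.

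For $k\ne0$, the divisor
$$d_k(z)=k\cdot\nabla N(z,0)=\partial_1N(z,0)\,\big(k_1+k_2\theta(z,0)\big)$$
has at most one zero in this disc. Such a zero is simple and real by injectivity, and is nonzero by nonresonance. For bounded $k_2$, all but finitely many $d_k$ are uniformly bounded away from zero.

Let $\mathcal R$ be the ring of formal series in $(x_2,y_2)$ with coefficients holomorphic on $\mathbb D$. Let $\mathcal M$ be the larger ring in which each coefficient may be divided by a polynomial in $I_1$ not vanishing at $0$.

Suppose $F=N+O_3\in\mathcal M$, and let $F_j$ be its part of degree $j\ge3$. Any chosen set of nonzero harmonics can be removed from $F_j$ by $e^{L_\chi}$, where
$$\chi=\sum_k\frac{(F_j)_{[k]}}{i\,d_k(I_1)}\in\mathcal M \tag{13}$$
and the sum runs over that set. Nothing else changes in degrees at most $j$. Elements of $\mathcal M$ are determined by their Taylor series at the origin. So removing all nonzero harmonics in this way produces the Birkhoff normal form of $F$.

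**Lemma 7.** Let $F=N+R+O_{D+1}\in\mathcal R$ be real, with $R$ of degree $D\ge3$. Suppose that $F$ has Birkhoff normal form $N$. Then $\overline R=0$, and every $R_{[k]}$ with $k\ne0$ is divisible by $d_k(I_1)$ in $\mathcal R$.

*Proof.* Step (13) shows that the normal form is $N+\overline R+O_{D+1}$, so $\overline R=0$.

Let $z_0$ be a zero of some divisor. Put $\lambda=-\theta(z_0,0)\in\mathbb Q$ and $J=I_1-\lambda I_2$. The harmonics with $d_k(z_0)=0$ are those with $k_1=\lambda k_2$. They are exactly the harmonics commuting with $J$.

Remove all the other harmonics, in all degrees. This introduces no pole at $z_0$ and gives
$$F^*=N+R^*+O_{D+1},\qquad R^*=\sum_{k_1=\lambda k_2}R_{[k]},\qquad \{F^*,J\}=0.$$
Removing the remaining harmonics conjugates $F^*$ to $N$. The generators used commute with $J$, but may have poles at $z_0$.

Near a point with $x_1=y_1=\sqrt{z_0}$, write
$$x_1=\sqrt{I_1}\,e^{i\phi},\qquad X=x_2e^{i\lambda\phi},\qquad Y=y_2e^{-i\lambda\phi}.$$
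The coordinates $(\phi,J,X,Y)$ are canonical. Series commuting with $J$ are independent of $\phi$, so they are series in $X,Y$ with parameter $J$. In particular,
$$N=N(J,0)+\delta XY+O((XY)^2),\qquad \delta=\partial_1N(J,0)\big(\theta(J,0)+\lambda\big).$$
The function $\delta$ has a simple zero at $J=z_0$, so it is a local parameter there. After subtracting $N(J,0)$, Lemma 6 applies to $F^*$ and $N$.

Write
$$R_{[k]}=x^{k_+}y^{k_-}I_2^{(D-|k_2|)/2}r_k(I_1),$$
where $k_\pm$ are the positive and negative parts of $k$. The polynomial $g_0$ of Lemma 6 satisfies
$$g_0(t,t^{-1})=\sum_{k_1=\lambda k_2}(\sqrt{z_0})^{|k_1|}r_k(z_0)\,t^{k_2},$$
and all its positive powers have constant term zero.

Since $F$ and $z_0$ are real, $r_{-k}(z_0)$ is the complex conjugate of $r_k(z_0)$. If one of these numbers were nonzero, the Laurent polynomial would contain both positive and negative powers, contradicting [DK]. So they all vanish. The zeros of the divisors are simple, and the lemma follows. ∎

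By Lemma 7, the generator (13) that removes $R$ is real and lies in $\mathcal R$. We can therefore proceed by induction on $D$, starting from $K$. By the Baker–Campbell–Hausdorff formula,
$$K=e^{L_\psi}N,\qquad \psi\in\mathcal R,\quad \psi=O_3. \tag{14}$$
Put $\hat I_2=e^{L_\psi}I_2\in\mathcal R$. This is a formal integral of $K$ whose Taylor series at the origin begins with $I_2$. It remains to show that it converges.

### 4.4 Convergence

We use an order-doubling iteration, in the spirit of [R1, I].

Near the circle $\Gamma=\{|x_1|=r/2,\ y_1=x_2=y_2=0\}$, use coordinates $(\phi,w,x_2,y_2)$, where now
$$x_1=\tfrac r2e^{i\phi},\qquad w=\theta(I)-\theta(0).$$
Let
$$\mathcal D(s,\rho)=\{|\operatorname{Im}\phi|<s,\ |w|<s,\ |x_2|<\rho,\ |y_2|<\rho\}.$$
Fix small $s_0,\rho_0<1$ such that, on $\mathcal D(s_0,\rho_0)$, we have $(x_1,y_1)\in\mathbb D$ and the functions $K$, $N$, $1/\partial_1N$ and the coefficients of the Poisson bracket are holomorphic and bounded.

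The operator $L_N$ multiplies $f(w)e^{ik\phi}x_2^ay_2^b$ by
$$i\,\partial_1N\cdot\big(k+(a-b)(\theta(0)+w)\big). \tag{15}$$
We need two observations.

**(A)** Suppose $\psi=O_j$, $j\ge3$, and $e^{L_\psi}N=N+O_{j+1}$. By (15), the part $Z$ of $\psi$ of degree $j$ is a function of $w$ and $I_2$. So $e^{L_\psi}e^{-L_Z}=e^{L_{\psi'}}$ with $\psi'=O_{j+1}$, and this operator acts on $N$ and $I_2$ as $e^{L_\psi}$ does.

**(B)** Suppose $f$ is holomorphic on $|w|<s$ and $|(w-c)f|\le1$ there, for some $c\in\mathbb C$. Then $|f|\le3/\sigma$ on $|w|<s-\sigma$. This is immediate if $|w-c|\ge\sigma/3$. Otherwise apply the maximum principle on the circle of radius $2\sigma/3$ about $w$.

We construct maps $\Phi_\nu:\mathcal D(s_\nu,\rho_\nu)\to\mathcal D(s_0,\rho_0)$, starting from $\Phi_0=\mathrm{id}$. Each is a composition of time-one maps of Hamiltonians $O_3$, and
$$K\circ\Phi_\nu=N+R,\qquad R=O_m,\qquad m=2^\nu+2.$$
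The remainder $R$ is bounded by $\sup|K|+\sup|N|$, independently of $\nu$.

**The inductive step.** By (14) and (A), $K\circ\Phi_\nu=e^{L_{\psi_\nu}}N$ for a formal series $\psi_\nu=O_m$ whose coefficients are holomorphic on $|\operatorname{Im}\phi|,|w|<s_\nu$. Delete from $\psi_\nu$ its harmonic zero and its terms of degree at least $2m-2$, and call the result $\chi$. Then
$$R=-L_N\chi+O_{2m-2},\qquad e^{-L_\chi}(N+R)=N+O_{2m-2}.$$

Each coefficient $\chi_{kab}(w)$ is holomorphic. By (15), its product with $k+(a-b)(\theta(0)+w)$ is the corresponding coefficient of $iR/\partial_1N$. Put $\sigma=2^{-\nu}s_0/12$. Cauchy's estimates and (B) give
$$|\chi_{kab}(w)|\le C\sigma^{-1}e^{-s_\nu|k|}\rho_\nu^{-a-b}\qquad(|w|<s_\nu-\sigma).$$
When $a=b$ the factor is a nonzero integer, and (B) is not needed. Summing, for any $\rho\le\rho_\nu$,
$$|\chi|\le Cm^2\sigma^{-2}(\rho/\rho_\nu)^m\quad\text{on }\mathcal D(s_\nu-\sigma,\rho).$$
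So on $\mathcal D(s_\nu-2\sigma,(1-\sigma)\rho)$, the Hamiltonian vector field of $\chi$ is bounded by $C^{\nu+1}\rho^{-1}(\rho/\rho_\nu)^m$, with $C$ independent of $\nu$.

Define $\rho\le\rho_\nu$ by
$$\rho^{m-2}=C_1^{-\nu-1}\rho_\nu^m,$$
where the constant $C_1$ is so large that this bound is at most $\sigma\rho$ for every $\nu$. Put $s_{\nu+1}=s_\nu-3\sigma$ and $\rho_{\nu+1}=(1-2\sigma)\rho$. The time-one map of $-\chi$ sends $\mathcal D(s_{\nu+1},\rho_{\nu+1})$ into $\mathcal D(s_\nu,\rho_\nu)$. Composing $\Phi_\nu$ with it defines $\Phi_{\nu+1}$, and $2m-2=2^{\nu+1}+2$ as required.

**The limit.** We have $s_\nu\ge s_0/2$ and
$$\log\frac1{\rho_{\nu+1}}\le(1+2^{1-\nu})\log\frac1{\rho_\nu}+C(\nu+1)2^{-\nu}.$$
Hence $\inf\rho_\nu>0$. On a fixed neighbourhood of $\Gamma$, the maps $\Phi_\nu-\mathrm{id}$ are uniformly bounded and their Taylor coefficients in $(x_2,y_2)$ stabilize. So $\Phi_\nu$ converges to a holomorphic map $\Phi=\mathrm{id}+O_2$. It is invertible near $\Gamma$ and satisfies $K\circ\Phi=N$.

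Applying (A) in all degrees gives $\hat I_2\circ\Phi=I_2$ formally. Thus $\hat I_2$ is the Taylor series in $(x_2,y_2)$ of $I_2\circ\Phi^{-1}$, which is holomorphic near $\Gamma$.

The coefficients of $\hat I_2$ are holomorphic on all of $\mathbb D$. Cauchy's estimates on a torus
$$|x_1|=r/2,\qquad |y_1|=|x_2|=|y_2|=\varepsilon$$
therefore bound its full Taylor series at the origin geometrically. So $\hat I_2$ is a convergent integral of $K$. It is functionally independent of $K$, because the leading terms $I_2$ and $H_0$ are independent. This proves $1\Rightarrow3$. ∎
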